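\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,esint,mathrsfs,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[citecolor=blue,colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\haus}{\mathscr{H}}
\newcommand{\Leb}{\mathscr{L}}
\newcommand{\di}{\,\mathrm{d}}
\newcommand{\rstr}{\mathbin{\llcorner}}
\DeclareMathOperator{\CD}{CD}
\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\MCP}{MCP}
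\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Rectifiability and Hilbert embeddings]{Rectifiability and Hilbert embeddings of non-collapsed $\CD(K,N)$, $\MCP(K,N)$ and Kato spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-collapsed $\CD(K,N)$ space, and more generally every non-collapsed $\MCP(K,N)$ space, is $N$-rectifiable. In particular $N$ is an integer, and at almost every point the tangent space is unique and normed. We assume neither infinitesimal Hilbertianity, nor non-branching, nor uniqueness of tangents. We also prove that entire balls of these spaces, and of non-collapsed strong Kato limits, embed in Hilbert space with biLipschitz distortion controlled by the curvature and volume bounds. When geodesics are almost everywhere unique, the balls that are far from normed balls satisfy a Carleson estimate. As an application, the Gromov--Hausdorff and intrinsic flat convergence of non-collapsed $\RCD$ and Kato spaces can be realized in $\ell^2$. The proofs replace splitting maps by a lower bound on the measure of the short geodesics that extend to long ones.
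\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Rectifiability under a lower Ricci bound was established by Cheeger--Colding \cite{CC} for limits of Riemannian manifolds, and by Mondino--Naber \cite{MN} for $\RCD(K,N)$ spaces; the non-collapsed synthetic theory is due to De Philippis--Gigli \cite{DPG}. Rectifiability is what allows such a space to carry a top-dimensional integral current, and so it underlies every comparison of Gromov--Hausdorff (GH) and intrinsic flat limits \cite{SW,MaPo,MP}. In their treatment of $\RCD$ and Kato spaces, Mondino--Perales \cite{MP} single out a full-measure biLipschitz decomposition as a key ingredient, and obtain it from harmonic splitting maps. See \cite{CMMP} for later work on orientability.
\smallskip

All these arguments rest on the splitting theorem or on the Bochner inequality for a linear Laplacian. Neither is available under the curvature-dimension condition $\CD(K,N)$ of Lott--Villani and Sturm \cite{LV,St}, which allows Finsler geometries, or under the weaker measure contraction property $\MCP(K,N)$ of Ohta \cite{Oh}. Whether $\CD(K,N)$ spaces are rectifiable is a basic problem of that theory. The closest result we know is due to Magnabosco--Mondino--Rossi \cite{MMR}. Using Carnot groups and Bate's theorem \cite{Ba}, they prove rectifiability of non-collapsed $\MCP(K,N)$ spaces, and of $\CD(K,N)$ spaces of Hausdorff dimension less than $5$, \emph{assuming} that the measure is pointwise Ahlfors regular and that tangents are almost everywhere unique.
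\smallskip

This paper goes beyond these works in two directions. It settles the rectifiability problem in the non-collapsed case, with no additional hypothesis. It also upgrades biLipschitz control on measurable pieces to a single biLipschitz embedding of the space, singular points included.
\smallskip

Throughout, $K\in\R$, $N\in(1,\infty)$ and $K_-:=\max\{-K,0\}$. Every $\CD(K,N)$ space is an $\MCP(K,N)$ space \cite{Ra}. On an $\MCP(K,N)$ space $(X,\dist,\meas)$ the density
\[
 \theta(x):=\lim_{r\downarrow0}\frac{\meas(B_r(x))}{\omega_Nr^N}\in(0,\infty]
\]
exists at every point, and we put $X_N:=\{\theta<\infty\}$. As in \cite{DPG}, the space is called \emph{non-collapsed} if $\meas=\haus^N$.

\begin{theorem}\label{thm-rect}
Let $(X,\dist,\meas)$ be an $\MCP(K,N)$ space with $\haus^N(X)>0$. Then $N$ is an integer and the following hold.
\begin{enumerate}[\rm(i)]
\item $\haus^N(X\setminus X_N)=0$ and $\meas\rstr X_N=\theta\,\haus^N$.
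\item Up to an $\haus^N$-negligible set, $X$ is a countable disjoint union of compact sets, on each of which some map of the form
\[
 x\mapsto\bigl(\dist(x,z_1),\dots,\dist(x,z_N)\bigr)\in\R^N
\]
is biLipschitz onto its image.
\item At $\haus^N$-a.e.\ point, the pointed GH tangent of $X$ is unique and is an $N$-dimensional normed space.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor-rect}
Every non-collapsed $\CD(K,N)$ or $\MCP(K,N)$ space is $N$-rectifiable, with a unique normed tangent at almost every point.
\end{corollary}

We turn to embeddings. A map $F$ into a Hilbert space has \emph{distortion at most $C$} if, after multiplying it by a constant,
$\dist(x,y)\le|F(x)-F(y)|\le C\dist(x,y)$. Strong Kato bounds are recalled in Section~\ref{SS:Kato}.

\begin{theorem}\label{thm-emb}
\leavevmode
\begin{enumerate}[\rm(i)]
\item Let $(X,\dist,\haus^N)$ be an $\MCP(K,N)$ space with $\haus^N(B_R(p))\ge vR^N$, where $0<v\le1$. Then $B_R(p)$ embeds in Hilbert space with distortion at most
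\[
 C(N,K_-R^2)\sqrt{1+\log(1/v)}.
\]
If $K\ge0$ and the volume bound holds for every $R$, then all of $X$ embeds, with the same bound.
\item Let $(M,g,p)$ be a complete Riemannian $N$-manifold satisfying the strong Kato bound \eqref{eq:Kato}, with $\vol_g(B_{\sqrt{t_0}}(p))\ge v>0$, or a pointed GH limit of such manifolds. Then $B_R(p)$ embeds in Hilbert space with distortion at most $C(N,f,t_0,v,R)$.
\end{enumerate}
\end{theorem}

As far as we know, this is new even for smooth manifolds with a lower Ricci bound. Colding--Naber \cite{CN} embedded the \emph{Reifenberg part} of a non-collapsed Ricci limit biLipschitzly in a Euclidean space, and the recent preprint \cite{OAI} constructs biLipschitz charts around \emph{regular} points of non-collapsed $\RCD$ spaces. Neither result covers the singular set, and neither is used here.

Our next result is a quantitative form of Theorem~\ref{thm-rect}. Let $\xi(x,r)$ be the infimum, over all norms on $\R^N$, of $r^{-1}$ times the pointed GH distance between $B_r(x)$ and the ball of radius $r$ of that norm.

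\begin{theorem}\label{thm-carl}
Let $(X,\dist,\haus^N)$ be an $\MCP(K,N)$ space with diameter at most $D$ and $\haus^N(X)\ge v>0$. Assume that almost every pair of points is joined by a unique geodesic. Then for every $\eps>0$, $p\in X$ and $0<R\le D$,
\[
 \int_0^R\haus^N\bigl(\{x\in B_R(p):\xi(x,r)>\eps\}\bigr)\frac{\di r}{r}\le C(\eps,K,N,D,v)\,R^N .
\]
\end{theorem}

The uniqueness assumption holds in essentially non-branching spaces \cite{CM}. The conclusion is the bilateral weak geometric lemma, which by Bate--Hyde--Schul \cite{BHS} characterizes uniform rectifiability of Ahlfors regular metric spaces. For $\RCD$ spaces, uniform rectifiability was proved by Hyde--Villa--Violo \cite{HVV}.

Finally, we return to convergence.

\begin{corollary}\label{cor-conv}
Let $X_i$ be compact spaces with uniformly bounded diameters and $\haus^N(X_i)\ge v>0$, converging to $X$ in the GH sense. Assume that the $X_i$ are either non-collapsed $\MCP(K,N)$ spaces, or closed Riemannian $N$-manifolds satisfying a common strong Kato bound.
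\begin{enumerate}[\rm(i)]
\item In the $\MCP$ case, $X$ is $N$-rectifiable and
$\limsup_i\haus^N(X_i)\le\haus^N(X)<\infty$.
\item Along a subsequence, there are uniformly biLipschitz embeddings $F_i:X_i\to\ell^2$ and $F:X\to\ell^2$ such that $F_i(x_i)\to F(x)$ whenever $x_i\to x$.
\item Suppose the $X_i$ are $\RCD(K,N)$ spaces without boundary, or Kato manifolds, and are oriented by currents $T_i$ in the sense of \cite{MP}. Along a further subsequence, $F_{i\sharp}T_i\to F_\sharp T$ in the flat distance of $\ell^2$, where $T$ orients $X$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{rem-sharp}
Theorem~\ref{thm-rect} needs the dimension of the space to equal the parameter $N$. The Heisenberg group has Hausdorff dimension $4$ and satisfies $\MCP(0,5)$ \cite{Ju}, but it is not rectifiable and does not embed in Hilbert space. It also shows that the square root in Proposition~\ref{prop-emb}, from which Theorem~\ref{thm-emb} follows, is optimal. For a ball of radius $n$ in the integer Heisenberg lattice, that proposition applies with $L=\log n+O(1)$, and the best possible distortion has order $\sqrt{\log n}$ by \cite{ANT}.
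\end{remark}

\begin{remark}
We do not prove rectifiability of collapsed $\CD(K,N)$ spaces. Outside the $\RCD$ and Kato classes we prove neither equality in Corollary~\ref{cor-conv}(i) nor agreement of the GH and intrinsic flat limits. The target of our embeddings is infinite-dimensional.
\end{remark}

\subsection*{Organization of the paper and ideas of the proofs}

Section~\ref{sec-prelim} isolates the one contraction inequality that we use, and recalls Cheeger's differentiation theorem.

Section~\ref{sec-ext} contains the main estimate, Lemma~\ref{lem-ext}. Suppose that the Bishop--Gromov ratio at $x$ is almost constant between two scales $r<s$, however far apart. Then the geodesics from $x$ to $B_s(x)$ fill most of $B_{2r}(x)$. Hence, for \emph{every} $y$ at distance $r$ from $x$, a definite fraction of the functions $\dist(z,\cdot)$, $z\in B_s(x)$, separate $x$ from $y$ by an amount comparable to $r$. In a non-collapsed space, the scales at each point fall into boundedly many ranges on which the ratio is almost constant. We choose the endpoints of these ranges as Lipschitz functions of the point, and use one Hilbert space for each range. A strong Kato bound gives the same contraction inequality after a conformal change.

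Section~\ref{sec-proofs} proves the main results. Almost every distance function is differentiable in a Cheeger chart at almost every point, so the separation estimate forces the chart itself to be biLipschitz. This gives Theorem~\ref{thm-rect}. For Theorem~\ref{thm-carl}, the parallelogram law shows that the embedding is almost affine along geodesics on most balls.

Several ideas come from earlier work. The use of distance functions to embed an almost Euclidean region is due to Colding--Naber \cite{CN}. Grouping scales according to volume growth is the measured descent of \cite{KLMN}; here we measure the growth relative to $r^N$. The passage from embeddability to rectifiability through differentiation goes back to Cheeger \cite[Section 14]{Ch}, see also \cite{CK}. The comparison of energies at two scales in Section~\ref{SS:carl} is modelled on \cite{KS}. The conformal change is that of Carron--Mondello--Tewodrose \cite{CMT}, and we combine it with a computation of Wei--Wylie \cite{WW}.

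\section{Preliminaries}\label{sec-prelim}

\subsection{Measure contraction}

A metric measure space $(X,\dist,\meas)$ is a complete, separable, geodesic space with more than one point, together with a Borel measure of full support which is finite on bounded sets. Balls are open. Geodesics are minimizing and parametrized on $[0,1]$ with constant speed, and $e_t(\gamma):=\gamma(t)$. We write $\dist_z:=\dist(z,\cdot)$.

\begin{definition}\label{def-MC}
Let $\psi:[0,\infty)\to[0,\infty)$ be continuous and non-decreasing, with $\psi(0)=0$. We say that $(X,\dist,\meas)$ satisfies $\MC(N,\psi)$ if, for every $x\in X$ and $s>0$, there is a probability measure $\Pi$ on the geodesics starting at $x$ such that $(e_1)_\sharp\Pi=\meas\rstr B_s(x)/\meas(B_s(x))$ and
\begin{equation}\label{eq:MC}
 (e_t)_\sharp\Pi\le t^{-N}e^{\psi(s)-\psi(ts)}\,\frac{\meas}{\meas(B_s(x))}
 \qquad\text{for all }t\in(0,1].
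\end{equation}
\end{definition}

Every $\MCP(K,N)$ space satisfies $\MC(N,\psi)$ with
\begin{equation}\label{eq:kappa}
 \psi(r)=\kappa r^2,\qquad\kappa:=K_-/6.
\end{equation}
To see this we may assume $K\le0$. The definition in \cite{Oh} gives $\Pi$, with contraction coefficient $t\,(\sinh(tu)/\sinh u)^{N-1}$ along a geodesic of length $u\sqrt{(N-1)/K_-}$, to be read as $t^N$ if $K=0$. The derivative of $\log(\sinh u/u)$ is at most $u/3$. So for lengths at most $s$ the coefficient is at least $t^Ne^{-\kappa s^2(1-t^2)}$.

Assume $\MC(N,\psi)$ and set
\[
 \ell(x,r):=\log\frac{\meas(B_r(x))}{r^N}-\psi(r).
\]
The measure $(e_t)_\sharp\Pi$ is concentrated on $B_{ts}(x)$, and \eqref{eq:MC} can be rewritten as
\begin{equation}\label{eq:MC2}
 (e_t)_\sharp\Pi\le e^{\ell(x,ts)-\ell(x,s)}\,\frac{\meas\rstr B_{ts}(x)}{\meas(B_{ts}(x))}.
\end{equation}
Comparing total masses shows that $\ell(x,\cdot)$ is non-increasing. Thus $\theta(x)$ exists, $\ell(x,0^+)=\log(\omega_N\theta(x))$, and
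\begin{equation}\label{eq:doubling}
 \meas(B_s(x))\le(s/r)^Ne^{\psi(s)}\meas(B_r(x))\qquad\text{for }0<r\le s.
\end{equation}
In particular $X$ is proper, and $\theta$ is bounded away from zero on bounded sets.

We use the standard density estimates \cite[Theorem 2.4.3]{AT}. For a Borel set $E$ and $a>0$,
\[
 \theta\ge a\text{ on }E\ \Rightarrow\ \meas(E)\ge a\haus^N(E),
 \qquad
 \theta\le a\text{ on }E\ \Rightarrow\ \meas(E)\le2^Na\haus^N(E).
\]
They have the following consequences.
\begin{enumerate}[(D1)]
\item The measure $\haus^N$ is finite on bounded sets, $\haus^N(X\setminus X_N)=0$, and $\meas$ and $\haus^N$ have the same negligible subsets of $X_N$.
\item If $\meas=\haus^N$, then $\theta\le1$ almost everywhere. By monotonicity of $\ell$ and lower semicontinuity of $x\mapsto\meas(B_r(x))$,
\begin{equation}\label{eq:Bishop}
 \haus^N(B_r(x))\le\omega_Ne^{\psi(r)}r^N\qquad\text{for all }x\in X,\ r>0.
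\end{equation}
\end{enumerate}

\subsection{Lipschitz differentiability}

A space satisfying $\MC(N,\psi)$ supports a local Poincar\'e inequality (for $\MCP$ spaces see \cite{EB}). Indeed, let $g$ be an upper gradient of $u$ and let $q>N$. By \eqref{eq:MC} and H\"older's inequality,
\[
 \fint_{B_s(x)}|u-u(x)|\di\meas
 \le s\int_0^1\!\!\int g(\gamma(t))\di\Pi\di t
 \le s\Bigl(e^{\psi(s)}\fint_{B_s(x)}g^q\di\meas\Bigr)^{1/q}\int_0^1t^{-N/q}\di t .
\]
Together with \eqref{eq:doubling}, this allows us to apply the next theorem. Its first part is \cite[Theorem 4.38]{Ch}, and its second part is \cite[Theorem 1.1]{DMR}.

\begin{theorem}[Cheeger; De Philippis--Marchese--Rindler]\label{thm-cheeger}
Let $(X,\dist,\meas)$ be uniformly locally doubling and support a local $(1,q)$-Poincar\'e inequality. Up to an $\meas$-negligible set, $X$ is covered by countably many \emph{charts} $(U,\varphi)$, with $U$ Borel and $\varphi:X\to\R^k$ Lipschitz, such that the following hold.
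\begin{enumerate}[\rm(i)]
\item For every Lipschitz $u:X\to\R$ and $\meas$-a.e.\ $x\in U$, there is a unique linear form $Du(x)$ on $\R^k$ with
\[
 u(y)-u(x)=Du(x)\bigl(\varphi(y)-\varphi(x)\bigr)+o(\dist(x,y))\qquad\text{as }y\to x.
\]
\item $\varphi_\sharp(\meas\rstr U)\ll\Leb^k$.
\end{enumerate}
The integer $k$ may depend on the chart.
\end{theorem}

\subsection{Strong Kato bounds}\label{SS:Kato}

Let $(M,g)$ be a complete Riemannian manifold without boundary, of dimension $N\ge2$. Write $P_t=e^{t\Delta}$ for its heat semigroup, and $\Ric_-$ for the negative part of the lowest Ricci eigenvalue. Fix $t_0>0$ and a non-decreasing $f:(0,t_0]\to[0,\infty)$ with $\int_0^{t_0}f(t)\,t^{-1}\di t<\infty$. The \emph{strong Kato bound} of \cite{CMT,MP} requires
\begin{equation}\label{eq:Kato}
 \mathrm k_t:=\Bigl\|\int_0^tP_s\Ric_-\di s\Bigr\|_\infty\le f(t)\qquad\text{for all }t\in(0,t_0].
\end{equation}
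If $\mathrm k_T\le1/2$, the smoothing estimate of Braun--G\"uneysu \cite{BG}, combined with Khasminskii's lemma, gives an absolute constant $C$ such that
\begin{equation}\label{eq:smoothing}
 \Lip(P_tw)\le Ct^{-1/2}\|w\|_\infty\qquad\text{for }w\in L^\infty(M),\ 0<t\le T.
\end{equation}

\section{Extension of short geodesics and biLipschitz embeddings}\label{sec-ext}

\subsection{Separation by distance functions}

Let $(X,\dist,\meas)$ satisfy $\MC(N,\psi)$. Define $\beta,\eta>0$ by
\begin{equation}\label{eq:betaeta}
 \beta:=24^{-N}e^{-\psi(3)},\qquad e^{2\eta}=1+\beta/2.
\end{equation}

\begin{lemma}\label{lem-ext}
Let $x,y\in X$ with $0<r:=\dist(x,y)\le1$, and let $s\ge2r$ satisfy
\[
 \ell(x,2r)-\ell(x,s)\le2\eta.
\]
Then
\[
 \meas\Bigl(\bigl\{z\in B_s(x):\dist(x,z)-\dist(y,z)\ge\tfrac34r\bigr\}\Bigr)\ge\frac\beta2\,\meas(B_s(x)).
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be given by Definition~\ref{def-MC}, and put $t:=2r/s$ and $\nu:=(e_t)_\sharp\Pi$. The ball $B':=B_{r/8}(y)$ satisfies $B'\subset B_{2r}(x)\subset B_{3r}(y)$. Thus $\meas(B')\ge\beta\,\meas(B_{2r}(x))$ by \eqref{eq:doubling}. By \eqref{eq:MC2},
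\[
 \nu(X\setminus B')\le e^{2\eta}(1-\beta)\le1-\beta/2.
\]
So the geodesics with $\gamma(t)\in B'$ have $\Pi$-measure at least $\beta/2$. For such a geodesic, let $w:=\gamma(t)$ and $z:=\gamma(1)$. Then
\[
 \dist(x,z)=\dist(x,w)+\dist(w,z)\ge\tfrac78r+\dist(y,z)-\tfrac18r.
\]
The claim follows, since $(e_1)_\sharp\Pi$ is the normalized measure on $B_s(x)$.
\end{proof}

\begin{corollary}\label{cor-sep}
Let $x\in X_N$. There is no sequence $y_j\to x$, $y_j\ne x$, such that
\begin{equation}\label{eq:invisible}
 \frac{\dist_z(y_j)-\dist_z(x)}{\dist(x,y_j)}\to0\qquad\text{for $\meas$-a.e.\ }z\in X.
\end{equation}
\end{corollary}

\begin{proof}
Since $\ell(x,0^+)<\infty$, there is $s>0$ with $\ell(x,0^+)-\ell(x,s)\le2\eta$. Lemma~\ref{lem-ext} applies with this same $s$ to all $y_j$ close to $x$. It shows that the quotients in \eqref{eq:invisible} do not converge to zero in measure on $B_s(x)$.
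\end{proof}

\subsection{Stopping radii and the embedding}

\begin{proposition}\label{prop-emb}
Let $(X,\dist,\meas)$ satisfy $\MC(N,\psi)$, and let $A\subset X$ have diameter at most $D$. Suppose that $\lambda>0$ and $L\ge0$ are such that, for all distinct $x,y\in A$,
\[
 \meas(B_D(x))\ge\lambda D^N,
 \qquad
 \meas\bigl(B_{\dist(x,y)}(x)\bigr)\le e^L\lambda\,\dist(x,y)^N.
\]
Then $A$ embeds in Hilbert space with distortion at most $C\sqrt{1+L}$, where $C$ depends only on $N$ and on the function $r\mapsto\psi(Dr)$.
\end{proposition}

\begin{proof}
Rescale the distance and the measure so that $D=1$. The constants $c,C>0$ below depend only on $N$ and on the rescaled $\psi$. Let $\eta$ be as in \eqref{eq:betaeta}, and choose $\Lambda\ge1$ with
\begin{equation}\label{eq:Lambda}
 N/\Lambda+\psi(r+2/\Lambda)-\psi(r)\le\eta\qquad\text{for all }r\in[0,2].
\end{equation}

\emph{Step 1: stopping radii.} For $a\in\R$ define
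\[
 \rho_a(x):=\min\Bigl\{2,\ \inf\bigl\{s+\Lambda\dist(x,y):\ y\in X,\ s>0,\ \ell(y,s)\le a\bigr\}\Bigr\},
\]
with $\inf\emptyset=\infty$. This function is $\Lambda$-Lipschitz, and
\begin{align}
 0<r<\rho_a(x)\quad&\Longrightarrow\quad\ell(x,r)>a,\label{eq:stop1}\\
 \rho_a(x)<r\le2\quad&\Longrightarrow\quad\ell(x,r)\le a+\eta.\label{eq:stop2}
\end{align}
For \eqref{eq:stop1}, take $y=x$ in the definition. For \eqref{eq:stop2}, choose $y,s$ with $\ell(y,s)\le a$ and $s+\Lambda d<r$, where $d:=\dist(x,y)$. Since $B_r(x)\subset B_{r+d}(y)$, monotonicity of $\ell$ and \eqref{eq:Lambda} give
\[
 \ell(x,r)\le\ell(y,r+d)+N\log(1+d/r)+\psi(r+d)-\psi(r)\le a+\eta.
\]

\emph{Step 2: one Lipschitz map for each level.} The function $s_a:=\rho_a/(4\Lambda)$ is $\frac14$-Lipschitz and at most $\frac12$. On the open set $\{s_a>0\}$ consider the measure
\[
 \di\mu_a(z):=\frac{\di\meas(z)}{\meas(B_{s_a(z)}(z))}.
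\]
If $z\in B_{s_a(x)}(x)$, then $\frac34s_a(x)\le s_a(z)\le\frac54s_a(x)$. By \eqref{eq:doubling}, every Borel set $E\subset B_{s_a(x)}(x)$ therefore satisfies
\begin{equation}\label{eq:mu}
 c\,\frac{\meas(E)}{\meas(B_{s_a(x)}(x))}\le\mu_a(E)\le C\,\frac{\meas(E)}{\meas(B_{s_a(x)}(x))}
\end{equation}
whenever $s_a(x)>0$. Define $F_a:X\to L^2(\mu_a)$ by
\[
 F_a(x)(z):=\bigl(s_a(x)-\dist(x,z)\bigr)_+ .
\]
The function $F_a(x)-F_a(y)$ is bounded by $\frac54\dist(x,y)$ in absolute value. It vanishes outside $B_{s_a(x)}(x)\cup B_{s_a(y)}(y)$, and this set has $\mu_a$-measure at most $C$. Hence $F_a$ is $C$-Lipschitz.

\emph{Step 3: every pair is separated by some level.} Let $x,y\in A$ with $r:=\dist(x,y)>0$. Choose $a\in\eta\mathbb Z$ with
\begin{equation}\label{eq:level}
 a+\eta<\ell(x,2r)\le a+2\eta,
\end{equation}
and put $s:=s_a(x)$. By \eqref{eq:stop2}, $\rho_a(x)\ge2r$, so $s\ge r/(2\Lambda)$. Also $|s_a(y)-s|\le r/4$. We claim that
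\begin{equation}\label{eq:lower}
 \|F_a(x)-F_a(y)\|_{L^2(\mu_a)}\ge c\,r.
\end{equation}

Suppose first that $s\le4r$. Let $\sigma:=\frac14\min\{s,r\}\ge s/16$. For $z\in B_\sigma(x)$,
\[
 F_a(x)(z)\ge s-\sigma,\qquad F_a(y)(z)\le\bigl(s-\tfrac34r+\sigma\bigr)_+ .
\]
The difference is at least $\min\{\frac34s,\frac14r\}\ge r/(4\Lambda)$. Since $\mu_a(B_\sigma(x))\ge c$ by \eqref{eq:mu} and \eqref{eq:doubling}, the claim follows in this case.

Suppose now that $s>4r$. Then $2r<s/2<\rho_a(x)$, and \eqref{eq:stop1} and \eqref{eq:level} give $\ell(x,2r)-\ell(x,s/2)\le2\eta$. Lemma~\ref{lem-ext} provides a set $E\subset B_{s/2}(x)$, with $\mu_a(E)\ge c$, on which $\dist(y,z)\le\dist(x,z)-\frac34r$. For $z\in E$,
\[
 F_a(y)(z)\ge s-\tfrac14r-\dist(x,z)+\tfrac34r=F_a(x)(z)+\tfrac12r .
\]
This proves \eqref{eq:lower}.

\emph{Step 4: counting the levels.} With $x,y,r$ as in Step 3, the hypotheses give
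\[
 \log\lambda-C\le\ell(x,2)\le\ell(x,2r)\le\ell(x,r)\le\log\lambda+L.
\]
Thus the levels chosen in \eqref{eq:level} all lie in a set $I\subset\eta\mathbb Z$ with at most $C(1+L)$ elements. The map $F:=\bigoplus_{a\in I}F_a$ is $C\sqrt{1+L}$-Lipschitz by Step 2, and satisfies $|F(x)-F(y)|\ge c\,\dist(x,y)$ on $A$ by Step 3.
\end{proof}

\subsection{Measure contraction under a strong Kato bound}

\begin{proposition}\label{prop-kato}
There is a function $\psi$, depending only on $N,f,t_0$, with the following property. If $(M,g)$ satisfies \eqref{eq:Kato}, then there is a smooth function $u$, with $1\le e^{2u}\le2$, such that the metric $\bar g:=e^{2u}g$ and the measure $\bar\meas:=e^{2u}\vol_g$ satisfy $\MC(N,\psi)$.
\end{proposition}

\begin{proof}
Put $\bar f(t):=f(t)+t$ and fix $T\le t_0$ with $\bar f(T)\le1/(8N)$. Choose a smooth $V$ with $\Ric_-\le V\le\Ric_-+1$, so that $\|\int_0^tP_sV\di s\|_\infty\le\bar f(t)$.

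\emph{Step 1: the conformal factor.} The operator
\[
 Gw:=N\int_0^\infty e^{-t/T}P_t(Vw)\di t
\]
preserves positivity, and its norm on $L^\infty$ is at most $N\bar f(T)\sum_{j\ge0}e^{-j}\le\frac14$. Hence $\phi:=\sum_{j\ge0}G^j1$ satisfies $1\le\phi\le2$ and $\phi=1+G\phi$. It solves $\Delta\phi+NV\phi=(\phi-1)/T$, so it is smooth. For $u:=\frac1N\log\phi$ we obtain
\[
 \Delta u+N|du|^2+V\le1/T.
\]
We have $\bar\meas=e^{-h}\vol_{\bar g}$ with $h:=(N-2)u$. The formulas for a conformal change give
\begin{equation}\label{eq:BE}
 \Ric_{\bar g}+\Hess_{\bar g}h=\Ric_g-(N-2)\,du\otimes du-(\Delta u)\,g\ge-\bar g/T .
\end{equation}

\emph{Step 2: a Dini modulus of continuity.} Let $0<r\le\sqrt T$, set $\tau_j:=2^{-j}T$, and choose $J$ with $\tau_J\le r^2<2\tau_J$. Split the integral defining $G\phi$ over $[0,\tau_J]$, over $[\tau_j,2\tau_j]$ for $1\le j\le J$, and over $[T,\infty)$. With $C=C(N)$, the first piece is bounded by $C\bar f(r^2)$. The $j$-th piece is $P_{\tau_j}$ applied to a function bounded by $C\bar f(\tau_j)$. The last piece is $P_T$ applied to a function bounded by $C$. By \eqref{eq:smoothing}, points $x,y$ at distance at most $r$ satisfy
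\[
 |h(x)-h(y)|\le C\Bigl(\bar f(r^2)+r\sum_{j\ge1:\ 2\tau_j>r^2}\tau_j^{-1/2}\bar f(\tau_j)+rT^{-1/2}\Bigr).
\]
The right-hand side is integrable on $(0,\sqrt T)$ against $\di r/r$, because $\int_0^T\bar f(t)\,t^{-1}\di t$ and $\sum_j\bar f(\tau_j)$ are finite. Let $\omega(r)$ be the supremum of $|h(x)-h(y)|$ over all $(M,g)$ and $V$ as above and all $x,y$ at $g$-distance at most $r$. Then $\omega$ is bounded and non-decreasing, and we can define
\[
 \psi(r):=\frac{r^2}{6T}+2\int_0^r\frac{\omega(t)}{t}\di t .
\]

\emph{Step 3: comparison.} Use polar coordinates for $\bar g$ at a point. Along a unit speed minimizing geodesic, let $H(r)$ be the mean curvature of the distance sphere, and let $\mathcal J(r)$ be the density of $\bar\meas$, so that $(\log\mathcal J)'=H-h'$. The Riccati inequality and \eqref{eq:BE} give
\[
 (r^2H)'\le2rH-\frac{r^2H^2}{N-1}+r^2\Bigl(\frac1T+h''\Bigr)\le N-1+r^2\Bigl(\frac1T+h''\Bigr).
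\]
Integrating by parts twice, and using $g\le\bar g$, we get
\[
 H-h'\le\frac{N-1}{r}+\frac r{3T}-\frac2{r^2}\int_0^r\bigl(h(r)-h(t)\bigr)\di t
 \le\frac{N-1}{r}+\psi'(r)
\]
for a.e.\ $r$. Off the cut locus, the contraction by a factor $t$ towards the pole is injective. Its Jacobian with respect to $\bar\meas$ is
\[
 t\,\mathcal J(tr)/\mathcal J(r)\ge t^Ne^{\psi(tr)-\psi(r)}.
\]
Since $r\psi'(r)$ is non-decreasing, $\psi(r)-\psi(tr)\le\psi(s)-\psi(ts)$ for $r\le s$. This is \eqref{eq:MC}.
\end{proof}

\section{Proofs of Main Results}\label{sec-proofs}

\subsection{Rectifiability}

\begin{proof}[Proof of Theorem~\ref{thm-rect}]
By (D1), $\meas(X_N)>0$. Let $(U,\varphi)$, with $\varphi:X\to\R^k$, be a chart from Theorem~\ref{thm-cheeger} such that $\meas(U\cap X_N)>0$. The set of pairs $(x,z)$ such that $\dist_z$ is differentiable at $x$ is Borel, and $D\dist_z(x)$ is a Borel function on it. By Fubini's theorem, $\meas$-a.e.\ $x\in U\cap X_N$ has the property
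\begin{equation}\label{eq:good}
 \dist_z\text{ is differentiable at $x$ for $\meas$-a.e.\ }z\in X.
\end{equation}

\emph{Step 1: the chart is biLipschitz on pieces.} At every $x\in U\cap X_N$ satisfying \eqref{eq:good},
\begin{equation}\label{eq:liminf}
 \liminf_{y\to x}\frac{|\varphi(y)-\varphi(x)|}{\dist(x,y)}>0.
\end{equation}
Otherwise the quotient tends to zero along a sequence $y_j\to x$. Then \eqref{eq:good} implies \eqref{eq:invisible}, contrary to Corollary~\ref{cor-sep}.

Every point satisfying \eqref{eq:liminf} belongs to one of the closed sets
\[
 \bigl\{x:\ |\varphi(y)-\varphi(x)|\ge\dist(x,y)/n\ \text{ for all }y\in B_{1/n}(x)\bigr\},\qquad n\in\mathbb N.
\]
The map $\varphi$ is biLipschitz on each subset of diameter less than $1/n$ of the $n$-th set. Hence every Borel subset of $U\cap X_N$ of positive measure contains a compact set $E$, with $\meas(E)>0$, on which $\varphi$ is biLipschitz.

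\emph{Step 2: $k=N$.} Let $E$ be such a set. By (D1), $0<\haus^N(E)<\infty$, so $E$ has Hausdorff dimension $N$. By Theorem~\ref{thm-cheeger}(ii), $\Leb^k(\varphi(E))>0$, so $\varphi(E)$ has Hausdorff dimension $k$. Therefore $k=N$. In particular $N$ is an integer, and $\varphi$ maps the $\meas$-negligible subsets of $E$ exactly onto the $\Leb^N$-negligible subsets of $\varphi(E)$.

\emph{Step 3: distance coordinates.} Let $x\in E$ satisfy \eqref{eq:good}, and suppose that $\varphi(x)$ is a Lebesgue density point of $\varphi(E)$. This holds for a.e.\ $x\in E$. Given a unit vector $w\in\R^N$, choose $y_j\in E\setminus\{x\}$ with
\[
 y_j\to x,\qquad\frac{\varphi(y_j)-\varphi(x)}{|\varphi(y_j)-\varphi(x)|}\to w.
\]
If $D\dist_z(x)(w)=0$ for a.e.\ $z$, then \eqref{eq:invisible} holds, which is impossible. So no proper subspace of $(\R^N)^*$ contains $D\dist_z(x)$ for a.e.\ $z$. Choosing the points one at a time, we see that $D\dist_{z_1}(x),\dots,D\dist_{z_N}(x)$ are linearly independent for a set of $N$-tuples of positive $\meas^{\otimes N}$-measure.

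By Fubini's theorem, a single tuple works for all $x$ in a subset of $E$ of positive measure. At those points \eqref{eq:liminf} also holds with $(\dist_{z_1},\dots,\dist_{z_N})$ in place of $\varphi$. As in Step 1, this map is biLipschitz on a compact subset of $E$ of positive measure.

Thus every Borel subset of $X_N$ of positive measure contains a compact set of positive measure on which a distance map is biLipschitz. A maximal disjoint family of such sets is countable and covers almost all of $X_N$. With (D1), this proves (ii).

\emph{Step 4: density and tangents.} By (ii), $X$ is $N$-rectifiable. Kirchheim's theorem \cite[Theorem 9]{Ki} gives $\haus^N(B_r(x))/(\omega_Nr^N)\to1$ at $\haus^N$-a.e.\ $x$. Differentiating $\haus^N\ll\meas$ with respect to the locally doubling measure $\meas$ gives $\haus^N=\theta^{-1}\meas\rstr X_N$. This proves (i).

Let $E$ be as in Step 1 and let $\Phi:=(\varphi|_E)^{-1}$. By metric differentiability \cite[Theorem 2]{Ki}, for a.e.\ $a\in\varphi(E)$ there is a seminorm $\|\cdot\|_a$ such that
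\[
 \dist(\Phi(b),\Phi(b'))=\|b-b'\|_a+o(|b-a|+|b'-a|)\qquad\text{for }b,b'\in\varphi(E).
\]
For a.e.\ $a$, moreover, $a$ is a density point of $\varphi(E)$ and $\Phi(a)$ is an $\meas$-density point of $E$. Then $\varphi(E)$ is $o(r)$-dense in the Euclidean ball $B_r(a)$, and $\|\cdot\|_a$ is a norm because $\Phi$ is biLipschitz. By \eqref{eq:doubling}, $E$ is $o(r)$-dense in $B_r(\Phi(a))$. Hence $(X,r^{-1}\dist,\Phi(a))$ converges to $(\R^N,\|\cdot\|_a,0)$ as $r\downarrow0$. Countably many such sets $E$ cover almost all of $X_N$, and (iii) follows.
\end{proof}

Corollary~\ref{cor-rect} is the case $\meas=\haus^N$.

\subsection{Proof of Theorem~\ref{thm-emb}}

Ultraproducts of Hilbert spaces are Hilbert spaces. Hence embeddability with distortion at most $C$ passes to increasing unions of metric spaces and to GH limits.

(i) Apply Proposition~\ref{prop-emb} to $A=B_R(p)$, with $D=2R$ and $\psi$ as in \eqref{eq:kappa}. For $x\in A$ we have $\haus^N(B_D(x))\ge2^{-N}vD^N$. By \eqref{eq:Bishop}, we may therefore take
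\[
 \lambda=2^{-N}v,\qquad L=\log(1/v)+C(N,K_-R^2).
\]
If $K\ge0$, the resulting bound does not depend on $R$, and the last assertion follows.

(ii) It suffices to treat manifolds. Let $\bar g,\bar\meas,\psi$ be given by Proposition~\ref{prop-kato}, and use $\bar g$-balls. Let $A$ be the $g$-ball of radius $R$ about $p$, and put $D:=4(R+\sqrt{t_0})$. Then $\bar\meas(B_D(x))\ge v$ for $x\in A$. The density of $\bar\meas$ is $e^{-h}\le1$, so monotonicity of $\ell$ gives $\bar\meas(B_r(x))\le\omega_Ne^{\psi(D)}r^N$ for $r\le D$. Proposition~\ref{prop-emb} applies with constants depending only on $N,f,t_0,v,R$. Since $g\le\bar g\le2g$, the claim follows.\qed

\subsection{Proof of Theorem~\ref{thm-carl}}\label{SS:carl}

Rescale so that $D=1$, and write $\meas=\haus^N$. Constants depend only on $K,N,D,v$ unless otherwise stated. By \eqref{eq:doubling}, \eqref{eq:Bishop} and Theorem~\ref{thm-emb},
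\[
 c\,r^N\le\meas(B_r(x))\le C\,r^N\qquad\text{for }0<r\le6,
\]
and there is a map $F$ into Hilbert space with $c\,\dist(x,y)\le|F(x)-F(y)|\le\dist(x,y)$.

For a.e.\ pair $(x,y)$, let $w(x,y)=w(y,x)$ be the midpoint of the unique geodesic. This map is measurable. For a.e.\ $x$ and all $s$, the measure $(e_{1/2})_\sharp\Pi$ in Definition~\ref{def-MC} is the image under $w(x,\cdot)$ of the normalized measure on $B_s(x)$. Define
\begin{gather*}
 b(x,y):=|F(x)+F(y)-2F(w(x,y))|,\\
 \alpha(x,r):=\frac1{r^{N+2}}\int_{B_r(x)}b(x,y)^2\di\meas(y),
 \qquad
 \delta(x,r):=\alpha(x,r)+\ell(x,r/2)-\ell(x,r).
\end{gather*}

\emph{Step 1: $\delta$ satisfies a Carleson estimate.} We claim that, for $R\le2$,
\begin{equation}\label{eq:carl}
 \int_0^R\int_{B_R(p)}\delta(x,r)\di\meas(x)\frac{\di r}r\le CR^N.
\end{equation}
The terms involving $\ell$ telescope, and $\ell(x,0^+)-\ell(x,R)\le C$. To estimate $\alpha$, set for $r\le R$
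\begin{gather*}
 Q_r:=\{(x,y):x,y\in B_{3R-r}(p),\ \dist(x,y)<r\},\\
 \mathcal E(r):=\frac1{r^{N+2}}\int_{Q_r}|F(x)-F(y)|^2\di(\meas\otimes\meas).
\end{gather*}
Then $0\le\mathcal E(r)\le CR^N$. The maps $(x,y)\mapsto(x,w)$ and $(x,y)\mapsto(y,w)$, with $w=w(x,y)$, send $Q_r$ into $Q_{r/2}$. By \eqref{eq:MC}, each pushes $(\meas\otimes\meas)\rstr Q_r$ to a measure bounded by $2^Ne^{\kappa r^2}\meas\otimes\meas$. We integrate over $Q_r$ the parallelogram identity
\[
 |F(x)-F(y)|^2+b(x,y)^2=2|F(x)-F(w)|^2+2|F(y)-F(w)|^2
\]
and obtain
\[
 \mathcal E(r)+\int_{B_R(p)}\alpha(x,r)\di\meas(x)\le e^{\kappa r^2}\mathcal E(r/2)\le\mathcal E(r/2)+Cr^2R^N.
\]
Integration against $\di r/r$ gives \eqref{eq:carl}.

\emph{Step 2: approximate midpoints and reflections.} For each $\zeta\in(0,1)$ there is $\tau>0$ with the following property. Let $o\in X$ and $s\le1$ satisfy
\begin{equation}\label{eq:small}
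 \int_{B_s(o)}\delta(\cdot,s)\di\meas\le\tau s^N.
\end{equation}
Then for all $x,y\in B_{s/8}(o)$ there are $w,y'\in X$ such that
\begin{align}
 &\dist(x,w),\ \dist(w,y)\le\tfrac12\dist(x,y)+\zeta s,\qquad|F(x)+F(y)-2F(w)|\le\zeta s,\label{eq:mid}\\
 &|F(x)+F(y')-2F(y)|\le\zeta s.\label{eq:refl}
\end{align}

To prove this, put $\sigma:=\zeta/10$. By \eqref{eq:small}, there is $x'\in B_{\sigma s}(x)$ with $\delta(x',s)\le\tau':=C\sigma^{-N}\tau$, and we may take it to be joined to almost every point by a unique geodesic. Let
\[
 \mathcal G:=\{z\in B_s(x'):b(x',z)\le\sigma s\}.
\]
Then $\meas(B_s(x')\setminus\mathcal G)\le\tau'\sigma^{-2}s^N$. If $\tau$ is small, $\mathcal G$ meets $B_{\sigma s}(y)$ at a point $z$, and $w:=w(x',z)$ satisfies \eqref{eq:mid}.

Next, $B_{\sigma s}(y)\subset B_{s/2}(x')$, and $\ell(x',s/2)-\ell(x',s)\le\tau'$. By \eqref{eq:MC2}, the proportion of points $z\in B_s(x')$ with $w(x',z)\in B_{\sigma s}(y)$ is at least $1-e^{\tau'}(1-c\sigma^N)$. For small $\tau$ this exceeds the proportion of points outside $\mathcal G$. So one of these points lies in $\mathcal G$, and it can be taken as $y'$ in \eqref{eq:refl}.

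\emph{Step 3: rigidity.} For each $\eps>0$ there is an integer $n\ge2$ with the following property: if $s=nr\le1$, and the conclusion of Step 2 holds at $o$ with $\zeta=n^{-2}$, then $\xi(o,r)\le\eps$.

Suppose not, and take a counterexample $(X_n,o_n,r_n,F_n)$ for every $n$. A subsequence of $(X_n,r_n^{-1}\dist,o_n)$ converges to a proper space $(Y,\dist,o)$, which carries an Ahlfors $N$-regular measure. The maps $r_n^{-1}(F_n-F_n(o_n))$ have an ultralimit, which is a biLipschitz embedding of $Y$ in a Hilbert space. Identify $Y$ with its image, which is closed.

By \eqref{eq:mid} and \eqref{eq:refl}, for all $x,y\in Y$ the points $(x+y)/2$ and $2y-x$ belong to $Y$, and $(x+y)/2$ is a $\dist$-midpoint of $x$ and $y$. Thus $Y$ is a linear subspace. It is locally compact and has Hausdorff dimension $N$, so its dimension is $N$. Iterating the midpoint property and using continuity gives
\[
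 \dist(x,x+tv)=t\,\dist(x,x+v)\qquad\text{for all }x,v\in Y,\ t>0.
\]
Moreover $|\dist(x,x+tv)-\dist(0,tv)|\le C|x|$. Dividing by $t$ and letting $t\to\infty$ shows that $\dist$ is translation invariant. So $\dist$ comes from a norm, which contradicts $\xi(o_n,r_n)>\eps$.

\emph{Step 4: conclusion.} Fix $\eps$. Take $n$ from Step 3, and $\tau$ from Step 2 with $\zeta=n^{-2}$. If $nr\le R$ and $\xi(o,r)>\eps$, then \eqref{eq:small} fails for $s=nr$. Integrating in $o$ gives
\[
 \meas\bigl(\{o\in B_R(p):\xi(o,r)>\eps\}\bigr)\le\frac C\tau\int_{B_{2R}(p)}\delta(\cdot,nr)\di\meas .
\]
By \eqref{eq:carl}, the scales $r\le R/n$ contribute at most $C\tau^{-1}R^N$ to the integral in the theorem. The remaining scales contribute at most $CR^N\log n$.\qed

\subsection{Proof of Corollary~\ref{cor-conv}}

(i) Pass to a subsequence that realizes the upper limit and along which the measures $\haus^N$ converge to a measure $\meas$ on $X$. By \eqref{eq:doubling} and \eqref{eq:Bishop}, $\meas$ has full support and $\theta\le1$ everywhere. The limit is an $\MCP(K,N)$ space by the stability theorem in \cite{Oh}. By (D1), $0<\haus^N(X)<\infty$. Theorem~\ref{thm-rect} shows that $X$ is $N$-rectifiable and that $\meas=\theta\haus^N\le\haus^N$.

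(ii) Theorem~\ref{thm-emb} gives uniformly biLipschitz embeddings $F_i$ into a separable Hilbert space. In the Kato case, its volume hypothesis follows from $\haus^N(X_i)\ge v$, Proposition~\ref{prop-kato} and \eqref{eq:doubling}. Choose a dense sequence $(x^j)_{j\ge1}$ in $X$, and points $x_i^j\in X_i$ with $x_i^j\to x^j$. By Gram--Schmidt, after composing with isometries we may assume that $F_i$ takes values in $\ell^2$, that $F_i(x_i^1)=0$, and that $F_i(x_i^j)$ lies in a fixed finite-dimensional subspace depending only on $j$. Along a diagonal subsequence, $F_i(x_i^j)$ converges for every $j$. The limits extend to a biLipschitz map $F$ on $X$, and the uniform Lipschitz bound gives the stated convergence.

(iii) We use \cite[Theorems 1.5 and 1.6]{MP}. They show that, along a subsequence, $X_i$ and $X$ embed isometrically in a common complete space $W$, in which $X_i\to X$ in the Hausdorff distance and $T_i\to T$ in the flat distance, where $T$ orients $X$. We make this choice before the construction in (ii).

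Let $g:\ell^2\to\R$ be Lipschitz. By (ii), the graphs of $g\circ F_i$ converge to the graph of $g\circ F$ in the Hausdorff distance. Their McShane extensions to $W$, taken with a common Lipschitz constant, therefore converge uniformly. The currents $T_i$ have bounded mass and no boundary, so \cite[Proposition 5.1]{AK} gives $F_{i\sharp}T_i\to F_\sharp T$ weakly. In a Banach space, a weakly convergent sequence of integral currents with bounded mass and boundary mass converges in the flat distance \cite[Theorem 1.4]{We}. This completes the proof.\qed

\end{document}
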